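\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\Sch}{\mathcal S}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Lens rigidity for parabolic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

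\begin{abstract}
The distinguished curves of a parabolic geometry on a manifold with boundary define lens data: the jet with which a curve leaves the manifold and its travel time, as functions of the jet with which it enters. We show that these data determine the Cartan connection up to isomorphism, for every type whose complexified flag manifold has no projective space as a factor. This holds locally under a weak convexity condition, and globally under a foliation condition. The geometries are smooth, and need not be normal, regular, or close to each other. For conformal and CR structures the unparametrized curves suffice. For Riemannian conformal structures the local result holds at every boundary point.
\end{abstract}

\maketitle

Conformal structures, CR structures, almost quaternionic structures, path geometries and several kinds of generic distributions can all be described by Cartan connections modelled on a flag manifold $G/P$, see \cite{CS}. \v Cap, Slov\'ak and \v Z\'adn\'\i k \cite{CSZ} gave a uniform treatment of the \textit{generalized geodesics} of these parabolic geometries, and showed that each of them is determined by a finite jet. The basic converse question is how much of the geometry can be recovered from the curves. It has been studied with the curves known throughout the manifold. For example, chains determine a CR structure up to conjugation \cite{Ch,CZ}, and symmetries of generalized geodesics are considered in \cite{DZ}.

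In Riemannian geometry one asks for much more, namely to recover a metric from the way in which geodesics enter and leave a region that cannot be observed, cf.\ \cite{Mi}. Stefanov, Uhlmann and Vasy \cite{SUV} solved this \textit{lens rigidity problem} in dimension at least three, locally near a strictly convex boundary point and globally in the presence of a convex foliation. Paternain, Uhlmann and Zhou \cite{PUZ} obtained the analogous result for a Yang--Mills field over a known metric. A conformal rigidity problem for null geodesics is treated in \cite{PW}. We know of no earlier result of this kind for conformal circles, or for the full class of geodesics of any of the types considered below.

In this paper we prove local and global lens rigidity for all parabolic geometries without projective factors, see Theorems \ref{4.1} and \ref{5.2}. Section \ref{1} introduces the data. In Section \ref{2} we prove by a highest weight argument that the geodesics tangent to any one complex hyperplane already detect every change of the Cartan connection. Section \ref{3} contains a uniqueness theorem for weighted ray transforms which needs only this algebraic fact. The two are combined in Section \ref{4}, and the last section gives the global result and examples.

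Several ideas are taken from the work just mentioned. The integral identity in \ref{4.2} adapts the pseudo-linearization of \cite{SU}. Exponential weights along a convex foliation and layer stripping come from \cite{UV}, and a semiclassical version from \cite{Va}. As in \cite{PUZ}, we use a normal gauge and treat the difference of the curvatures as the main unknown. Those papers, and \cite{PSUZ} on invertible matrix weights, rest on the ellipticity of a normal operator. Our weights may have kernels that vary with the direction, and we replace ellipticity by a self-contained blow-up argument that sees all derivatives of the weight along a complex hyperplane.

\section{General concepts}\label{1}

\subsection{Parabolic geometries}\label{1.1}
We refer to \cite{CS} for background. Let $G$ be a real semisimple Lie group and $P$ a parabolic subgroup whose Lie algebra $\p$ contains no simple ideal of $\g$. Let $\g=\g_{-k}\oplus\dots\oplus\g_k$ be the corresponding grading, $\n$ and $\p_+$ its negative and positive parts, and $P_+=\exp\p_+$. We put $V=\g/\p$ and $n=\dim V$, and write $\overline Y\in V$ for the class of $Y\in\g$.

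A geometry of type $(G,P)$ is a principal $P$--bundle $\pi:\G\to M$ with a Cartan connection $\om\in\Omega^1(\G,\g)$. Its curvature function is $\kappa:\G\to\Lambda^2V^*\otimes\g$. A \textit{morphism} is a principal bundle map that preserves the Cartan connections. It covers a local diffeomorphism, and over a connected base it is determined by its value at one point. If $M$ has a boundary, everything is assumed to be smooth up to the boundary, and we extend the geometry a little beyond it in an arbitrary way.

We call the type \textit{non-projective} if no simple factor of $(\g_\C,\p_\C)$ is $\mathfrak{sl}(m+1,\C)$, $m\ge1$, with the stabilizer of a line or a hyperplane, or $\mathfrak{sp}(2m,\C)$ with the stabilizer of a line. These are the pairs whose flag manifold is a projective space.

\subsection{Geodesics}\label{1.2}
Put $\N=\Ad(P)\n=\Ad(P_+)\n$. For $b\in P_+$ and $v\in V$, let $X_b(v)$ be the unique element of $\Ad_b\n$ with class $v$. It is linear in $v$ and polynomial in $\log b$, and all elements of $\N$ have this form. The \textit{geodesics} are the curves
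$$
c^{u,X}(t)=\pi\bigl(\Fl^{\om^{-1}(X)}_t(u)\bigr),\qquad u\in\G,\quad 0\ne X\in\N .
$$
By equivariance of $\om$, these are the non-constant geodesics of type $\mathcal C_\n$ of \cite[Proposition 1.3]{CSZ}. In Riemannian conformal geometry they are the conformal circles with their projective parameters. In CR geometry they include the chains.

The development of $c^{u,X}$ with respect to $u$ is the immersed analytic curve $\exp(tX)P$ in $G/P$. Development is a bijection on germs of curves, and it is compatible with restrictions and reparametrizations, cf.\ \cite[1.2, 2.2]{CSZ}. This has two consequences, which hold both for parametrized curves and up to reparametrization.

(a) Whether $c^{u,X}$ and $c^{ub,Y}$ have the same germ at $0$ depends only on $b\in P$, $X$ and $Y$, and not on the geometry.

(b) Two geodesics that agree on one side of a point agree on both sides.

Moreover, the germ of a geodesic is determined by its $(k+2)$--jet \cite[Proposition 2.5]{CSZ}, so the germs below may be read as jets.

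\subsection{Lens data and scattering data}\label{1.3}
Let $(\G\to M,\om)$ and $(\tilde\G\to\tilde M,\tilde\om)$ be geometries of the same type on manifolds with boundary. A \textit{boundary identification} is an isomorphism of principal bundles $\Phi_0:\G|_{\partial M}\to\tilde\G|_{\partial\tilde M}$ such that $\Phi_0^*\tilde\om=\om$ on vectors tangent to $\G|_{\partial M}$, and such that $\tilde\om^{-1}(X)$ points inwards at $\Phi_0(u)$ whenever $\om^{-1}(X)$ does so at $u$. This is the analog of an isometry between the boundaries of two Riemannian manifolds. For $u\in\G|_{\partial M}$ we say that the germs of $c^{u,X}$ and $\tilde c^{\Phi_0(u),X}$ \textit{correspond}. By \ref{1.2}(a) this is a well defined bijection of germs.

A \textit{crossing} of $M$ is a geodesic on a compact interval which meets $\partial M$ exactly at its two ends, and does so transversally. We say that $\tilde M$ has the \textit{lens data} of $M$ if for each crossing of $M$ there is a crossing of $\tilde M$, defined on the same interval, with the corresponding initial and final germs. We say that $\tilde M$ has the \textit{scattering data} of $M$ if this holds with all parametrizations forgotten. In that case the crossing of $\tilde M$ need only be a compact oriented immersed arc which is locally a geodesic.

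We treat three settings at once, and say that the \textit{data match} in each of them.

(A) The type is non-projective, and $\tilde M$ has the lens data of $M$.

(B) The type is non-projective, $\g$ is simple with a contact grading, and $\tilde M$ has the scattering data of $M$. This includes CR, Lagrangian contact and Lie contact structures.

(C) Both geometries are normal conformal geometries of dimension $n\geq3$, of any signature, and $\tilde M$ has the scattering data of $M$.

\section{Infinitesimal rigidity}\label{2}

\subsection{Variations of geodesics}\label{2.1}
For $X\in\N$ consider
$$
\mathfrak k_X=\{Y:\overline{\ad_X^jY}=0\text{ for all }j\ge0\},\qquad
\mathfrak s_X=\{Y:\overline X\wedge\overline{\ad_X^jY}=0\text{ for all }j\ge0\}.
$$
For $X\neq0$ these consist of the $Y\in\g$ which, as vector fields on $G/P$, vanish along the curve $\exp(tX)P$, respectively are tangent to it. Put
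$$
L_XY=\bigl(\overline{\ad_X^jY}\bigr)_{j=0}^{2k}\ \text{ in case (A)},\qquad
L_XY=\bigl(\overline X\wedge\overline{\ad_X^jY}\bigr)_{j=0}^{2k}\ \text{ in cases (B), (C)}.
$$
Since $\ad_X^{2k+1}=0$, the kernel of $L_X$ is $\mathfrak k_X$ or $\mathfrak s_X$, respectively.

Now work in coordinates, fix a point $z$, and let $c$ be a curve with $c(0)$ close to $z$. In case (A), let $J_z(c)$ be the $2k$--jet of $c$ at $0$. In the other cases, fix a linear form $\lambda$ which does not vanish on the velocities under consideration, parametrize $c$ by $\lambda(c-z)$, and let $J_z(c)$ be the $2k$--jet of the result at $0$. For $u\in\G$ over $z$ and $Y\in\g$, let $\mathcal A(u,X)Y$ be the derivative of $u'\mapsto J_z(c^{u',X})$ at $u$ in the direction $\om^{-1}(Y)$.

\begin{lem*}
We have $L_X=R(u,X)\circ\mathcal A(u,X)$ for linear maps $R(u,X)$ that depend smoothly on $u$ and $X$.
\end{lem*}
\begin{proof}
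Transport $\om^{-1}(Y)(u)$ by the flow of $\om^{-1}(X)$ for time $s$, and let $Y(s)$ be the value of $\om$ on the result. The structure equation gives $\dot Y=-[X,Y]+\kappa(\overline X,\overline Y)$, and hence
$$
\overline{\ad_X^{j+1}Y}=-\tfrac d{ds}\overline{\ad_X^jY}+\overline{\ad_X^j\kappa(\overline X,\overline Y)}.
$$
The last term is linear in $\overline X\wedge\overline Y$. By induction, $L_XY(0)$ is a linear function, with smooth coefficients, of the $2k$--jet of $\overline{Y(s)}$ in case (A), and of $\overline X\wedge\overline{Y(s)}$ otherwise. Along the flow line, $\om$ identifies $\overline X$ with the velocity of $c^{u,X}$ and $\overline{Y(s)}$ with the variation field of the curves $c^{u',X}$. Apart from a change of variable, reparametrizing the curves only adds a multiple of the velocity to this field.
\end{proof}

\subsection{Geodesics tangent to a hyperplane}\label{2.2}
In this subsection $\g$ and all related objects are complex.

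\begin{thm*}
Let $(\g,\p)$ be non-projective, $H\subset V$ a hyperplane and $a:H\to\g$ a linear map. If $a(\overline X)\in\mathfrak k_X$ for all $X\in\N$ with $\overline X\in H$, then $a=0$. If $\g$ is simple with a contact grading, the same holds with $\mathfrak s_X$ in place of $\mathfrak k_X$.
\end{thm*}
\begin{proof}
Suppose first that $\g$ is simple, so that its rank is at least two. Fix a Borel subgroup of $P$ and a Cartan subalgebra adapted to the grading. Let $\Delta$ be the set of roots of $\p_+$, $\theta$ the highest root, and $\la\ ,\ \ra$ the Killing form. Let $Y\mapsto -Y^*$ be the conjugation of an adapted compact form, and choose root vectors with $e_\beta^*=e_{-\beta}$ and $\la e_\beta,e_{-\beta}\ra=1$.

Put $d(\beta)=\beta(\theta^\vee)$, and let $\g^{(i)}$ be the $i$--eigenspace of $\ad\theta^\vee$. Recall that $d(\theta)=2$, while $d\in\{0,1\}$ on all other positive roots. In type $A$, the simple roots with $d=1$ are the two end nodes. In the other types there is exactly one of them, and it has coefficient $2$ in $\theta$.

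The pairs $(H,\C a)$ with $a\ne0$ that satisfy the hypothesis form a closed $P$--invariant subvariety of a projective bundle over $\mathbb P(V^*)$. If it is not empty, Borel's fixed point theorem gives a pair that is fixed by the Borel subgroup. The only invariant line in $V^*\cong\p_+$ is $\C e_\theta$, so $H$ is spanned by the classes of the $e_{-\beta}$ with $\beta\in\Delta\setminus\{\theta\}$. We view $a$ as a map $e_\theta^\perp\to\g$ which vanishes on $\p$. It is a weight vector and commutes with $\ad e_\beta$ for all $\beta>0$. So its image contains $e_\theta$, and after scaling
$$
a(e_{-\alpha})=e_\theta\quad\text{for some }\alpha\in\Delta\setminus\{\theta\}.
$$
Then $a(e_{-\beta})$ has weight $\theta+\alpha-\beta$, and $\la a(Y),e_{-\theta}\ra=\la Y,e_\alpha\ra$ for all $Y\in e_\theta^\perp$.

\smallskip\noindent\textbf{Claim}: $a(e_{-\beta})=0$ for $\beta\ne\alpha$.

Otherwise $a(e_{-\beta})=ce_{\beta'}$ with $c\neq0$ and $\beta'=\theta+\alpha-\beta\ne\theta$. This forces $d(\alpha)=0$ and $d(\beta)=d(\beta')=1$. For a contact grading $d\geq1$ on $\Delta$, so we may assume the hypothesis with $\mathfrak k_X$. Any two elements of $\g^{(-1)}$ can be written as $Y=[e_{-\theta},Z]$ and $Y'=[e_{-\theta},Z']$ with $Z,Z'\in\g^{(1)}$, and
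$$
\la a(Y'),Y\ra=\la[Z,a(Y')],e_{-\theta}\ra=\la a([Z,Y']),e_{-\theta}\ra=\la[Z,[e_{-\theta},Z']],e_\alpha\ra .
$$
This is symmetric in $Z$ and $Z'$, because $[e_{-\theta},[Z,Z']]$ lies in the Cartan subalgebra. Hence $a(e_{-\beta'})=ce_\beta$, and in particular $\beta'\in\Delta$. So $X=e_{-\beta}+e_{-\beta'}\in\n$ satisfies $a(X)=cX^*$. The hypothesis gives $\ad_X^2X^*\in\p$, while $X^*\in\p_+=\p^\perp$. Thus
$$
0=\la\ad_X^2X^*,X^*\ra=-\la[X,X^*],[X,X^*]^*\ra ,
$$
so $[X,X^*]=0$. Then $\ad_X$ is both normal and nilpotent, which contradicts $X\neq0$. This proves the claim.

\smallskip
We now have $a(X)=\la X,e_\alpha\ra e_\theta$, and by continuity
\begin{equation}\label{top}
e_\theta\in\mathfrak s_X\quad\text{for all }X\in\n\text{ with }\overline X\in H.
\end{equation}

Suppose that $d(\gamma)=0$ for some $\gamma\in\Delta$, and take such a root of maximal height. There is a simple root $\alpha_i$ such that $\beta=\gamma+\alpha_i\in\Delta$, and by maximality $d(\beta)=d(\alpha_i)=1$. So $\beta'=\theta-\alpha_i$ is a root. It lies in $\Delta$, for otherwise $\alpha_i$ would be the only simple root in $\Delta$ and have coefficient $1$ in $\theta$, which is the excluded case in type $A$. The vector $[e_{-\beta},[e_{-\beta'},e_\theta]]$ is a nonzero multiple of $e_{-\gamma}$, and $[e_{-\beta},e_{-\beta'}]=0$ since $\beta+\beta'=\theta+\gamma$. Thus for $X=e_{-\beta}+e_{-\beta'}$ the element $\ad_X^2e_\theta$ has a nonzero $e_{-\gamma}$--component. This contradicts \eqref{top}.

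Therefore $d\ge1$ on $\Delta$. As the type is non-projective, $\Delta$ consists of all roots with $d\ge1$, and $\g$ is not of type $C$. So there is a long root $\beta$ with $d(\beta)=1$. The roots $\beta$ and $\theta-\beta$ give a subalgebra $\mathfrak{sl}(3,\C)$ which meets $\p$ in the upper triangular matrices, with $e_\theta\in\C E_{13}$. For $X=E_{21}+E_{32}$ we get $\ad_X^3E_{13}=3(E_{21}-E_{32})$, which again contradicts \eqref{top}.

Finally, let $\g$ be semisimple. Then $V$, $\N$ and $\mathfrak k_X$ split according to the simple ideals. Let $a_i$ be a component of $a$, and $H_i\subseteq V_i$ the projection of $H$, which has codimension at most one. We have $a_i(v)\in\mathfrak k_{X}$ whenever $X\in\N_i$ and $\overline{X}$ is the projection of $v\in H$. If $v'\in H$ projects to zero, then $a_i(v')=a_i(v+v')-a_i(v)$ lies in all these spaces. The simple case, applied to the product of $a_i(v')$ with a linear form, gives $a_i(v')=0$. So $a_i$ descends to $H_i$, and it vanishes there by the simple case.
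\end{proof}

\subsection{Two--forms}\label{2.3}
We return to real $\g$. In case (C) the space $V$ carries an inner product, and $\g_1=V^*$. For $f\in\Lambda^2V^*\otimes\g$ with $\g_1$--component $f_1$, put $(\tr f)(e)=\sum_if_1(e,e_i)(e^i)$, where $e_i$ and $e^i$ are dual bases of $V$. A normal conformal connection has $\tr\kappa=0$, since in each frame $\kappa_1$ is the Cotton--York tensor of a metric in the class, cf.\ \cite[1.6]{CS}.

\begin{prop*}
Let $H\subset V_\C$ be a complex hyperplane and $f\in\Lambda^2V_\C^*\otimes\g_\C$. Suppose that $L_{X_b(v)}f(e,v)=0$ for all $e\in V_\C$, all $v\in H$, and all $b$ in a nonempty open subset of $P_+$. In case (C), suppose also that $\tr f=0$. Then $f=0$.
\end{prop*}
\begin{proof}
The condition is polynomial in $\log b$, so it holds for all complex $b$. In cases (A) and (B), Theorem \ref{2.2} gives $f(e,v)=0$ for all $v\in H$, so $f=0$.

In case (C), let $v\in H$ be non-null. Then $f(e,v)$ is a conformal vector field on the complex quadric which is tangent to all curves $\exp(Z)\exp(tv)P$ with $Z\in\g_1$. In the chart in which $\g_1$ acts by translations, these are the lines parallel to the dual $v^\flat\in\g_1$ of $v$. If $\chi v^\flat$ is conformal for a function $\chi$, then a multiple of the metric has rank at most two, and it follows that $d\chi=0$. So $f(e,v)\in\C v^\flat$.

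The non-null vectors are dense in $H$, and $\dim H\geq2$. Hence $f(e,v)=\mu(e)v^\flat$ on $V_\C\times H$ for a linear form $\mu$, and skew symmetry gives $\mu|_H=0$. Thus $f(e,e')=\mu(e)e'^\flat-\mu(e')e^\flat$, and $0=\tr f=(n-1)\mu$.
\end{proof}

\section{Ray transforms with degenerate weights}\label{3}

\subsection{Annihilating families}\label{3.1}
Write points of $\R^n$ as $z=(x,y)\in\R\times\R^{n-1}$. Let $w$ be a smooth $\C^N$--valued one--form near $0$ such that, for some $\delta>0$,
\begin{equation}\label{supp}
w(\partial_x)=0,\qquad \supp w\subset\{x\le-\delta|y|^2\}.
\end{equation}
Let $v_0\ne0$ and $dx(v_0)=0$. An \textit{annihilating family} at $v_0$ consists of a smooth family of curves $\gamma(z,v,t)=z+tv+t^2q(z,v,t)$ and a smooth matrix valued function $A(z,v,t)$, both defined near $(0,v_0,0)$, with two properties. First, $q_0=q(0,v_0,0)$ satisfies $dx(q_0)>0$. Second, for each small $t_0>0$,
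\begin{equation}\label{ray}
\int_{-t_0}^{t_0}A(z,v,t)\,w\bigl(\dot\gamma(z,v,t)\bigr)\,dt=0\quad\text{for all }(z,v)\text{ close to }(0,v_0).
\end{equation}
For such $(z,v)$ the curve lies outside $\supp w$ when $t_0/2\le|t|\le t_0$. Nothing is assumed about the rank of $A$.

\begin{thm*}
Suppose that $0\in\supp w$, and let $\Pi\subset\ker dx$ be a real two--dimensional subspace. Then there are a complex hyperplane $H\subset\C^n$, a unit vector $v_0\in\Pi\cap H$, and a constant $\C^N$--valued two--form $f\neq0$ with the following properties.

\textup{(1)} For every annihilating family at $v_0$, all $e\in\C^n$, $v'\in H$ and $m\ge0$,
$$
\partial_{v'}^m\big|_{v=v_0}\bigl(A(0,v,0)f(e,v)\bigr)=0.
$$

\textup{(2)} If $C(z)\,dw=B(z)\,w$ near $0$, for smooth families of linear maps $B$ and $C$, then $C(0)f=0$.
\end{thm*}

Here $\partial_{v'}$ is the derivative in the variable $v$, extended complex linearly in $v'$. The proof occupies the rest of this section. After multiplying $w$ by a cutoff function of $x$, we may assume that it is defined on $\R^n$ with compact support. Put $F=dw$. By \eqref{supp},
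\begin{equation}\label{transport}
w(x,y)=-\int_0^\infty(i_{\partial_x}F)(x+s,y)\,ds ,
\end{equation}
and hence $0\in\supp F$.

\subsection{A norm}\label{3.2}
We use a variant of the supremum norm of the wave packet transform. Let $\Sch$ be the Schwartz space of $\R^n$, and fix $\phi\in\Sch$ whose Fourier transform equals $1$ on the unit ball. For $\tau\ge1$, a bounded continuous function $g$, and $z,\xi\in\R^n$, put $\rho=\tau+|\xi|$ and
$$
g_{z,\xi}(Z)=e^{i\xi\cdot Z/\sqrt\rho}\,g(z+Z/\sqrt\rho),\qquad
\|g\|_\tau=\sup_{z,\xi}\Bigl|\int g_{z,\xi}\,\phi\Bigr| .
$$
This is finite and invariant under translations of $g$.

\begin{lem*}
There is a continuous seminorm $Q$ on $\Sch$ such that $|\int g_{z,\xi}\psi|\le Q(\psi)\|g\|_\tau$ for all $g,z,\xi,\tau$ and all $\psi\in\Sch$.
\end{lem*}
\begin{proof}
For $\Xi\in\R^n$ put $\xi'=\xi+\sqrt\rho\,\Xi$, $\rho'=\tau+|\xi'|$ and $r=\sqrt{\rho'/\rho}$. Let $\phi_\Xi(Z)=r^ne^{i\Xi\cdot Z}\phi(rZ)$. Up to a factor of modulus one, the integral of $g_{z,\xi}$ against a translate of $\phi_\Xi$ equals $\int g_{z',\xi'}\phi$ for some $z'$. If the Fourier transform of $\psi$ is supported in the ball of radius $r$ around $\Xi$, then $\psi=\psi*\phi_\Xi$, and so $|\int g_{z,\xi}\psi|\le\|\psi\|_{L^1}\|g\|_\tau$.

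If $r<1/2$, then $\sqrt\rho\,|\Xi|\geq\rho-\rho'>3\rho/4$, and so $r\ge\rho^{-1/2}\geq3/(4|\Xi|)$. Thus $r\ge1/(2+2|\Xi|)$ in any case. Fix a partition of unity $\chi_j$ subordinate to balls with centers $\Xi_j$ and radii $1/(2+2|\Xi_j|)$, with bounded overlap and with derivatives bounded polynomially in $|\Xi_j|$. Then $Q(\psi)=\sum_j\|\mathcal F^{-1}(\chi_j\mathcal F\psi)\|_{L^1}$ has the required properties, where $\mathcal F$ is the Fourier transform.
\end{proof}

\subsection{The blow-up}\label{3.3}
Put $N_\tau=\|e^{\tau x}F\|_\tau$. For each $r>0$ there is a test function $\psi$ supported in $|z|<r$ with $\int F\psi\ne0$. Apply Lemma \ref{3.2}, with $z=\xi=0$, to the rescaling of $e^{-\tau x}\psi$. This gives $1\le C\tau^Ce^{r\tau}N_\tau$. Hence
\begin{equation}\label{lower}
e^{r\tau}N_\tau\to\infty\quad\text{as }\tau\to\infty,\quad\text{for every }r>0.
\end{equation}
Moreover, \eqref{transport} writes $e^{\tau x}w$ as an integral of translates of $-e^{\tau x}i_{\partial_x}F$ against $e^{-\tau s}ds$. Thus $\|e^{\tau x}w\|_\tau\le CN_\tau/\tau$.

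Choose $z_\tau,\xi_\tau$ at which at least half of the supremum $N_\tau$ is attained. View $h=(F,w)$ as a vector valued function, and put
$$
\ep=(\tau+|\xi_\tau|)^{-1/2},\qquad\zeta_\tau=\ep^2(\tau\,dx+i\xi_\tau),\qquad h_\tau=N_\tau^{-1}(e^{\tau x}h)_{z_\tau,\xi_\tau}.
$$
Up to a nonzero constant factor, $h_\tau(Z)$ equals $e^{\zeta_\tau(Z)/\ep}h(z_\tau+\ep Z)$. Choose unit vectors $v_\tau\in\Pi$ with $\xi_\tau\cdot v_\tau=0$, so that $\zeta_\tau(v_\tau)=0$.

By Lemma \ref{3.2} the $h_\tau$ are bounded in $\Sch'$. So along a sequence $\tau\to\infty$, to which we restrict from now on,
$$
h_\tau\to h_\infty=(F_\infty,0)\text{ in }\Sch',\qquad\zeta_\tau\to\zeta,\qquad v_\tau\to v_0 .
$$
Pairing with $\phi$ shows that $F_\infty\ne0$. We have $|\operatorname{Re}\zeta|+|\operatorname{Im}\zeta|=1$ and $\zeta(v_0)=0$, and we put $H=\ker\zeta$.

We claim that $z_\tau\to0$. Outside any neighborhood of $0$, the function $x$ has a negative upper bound on $\supp h$. So if a subsequence of the $z_\tau$ stayed away from $0$, then \eqref{lower} would give $h_\tau\to0$ locally uniformly along it, contradicting $F_\infty\neq0$.

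Choose $\psi_0\in C_c^\infty$ such that $f=\int F_\infty\psi_0\neq0$. An equation $C\,dw=Bw$ passes to the limit as $C(0)F_\infty=0$, which proves part (2) of Theorem \ref{3.1}.

\subsection{Passing to the limit}\label{3.4}
Fix an annihilating family at $v_0$. We use rescaled variables $(Z,U,T)$, defined by
$$
z=z_\tau+\ep Z,\qquad v=v_\tau+\ep U,\qquad t=\ep T.
$$
With $q=q(z,v,t)$, put
$$
W=Z+Tv+\ep T^2q,\qquad\Psi=T\zeta_\tau(U)+T^2\zeta_\tau(q).
$$

\begin{lem*}
Let $t_0$ be sufficiently small. Let $b_\tau(Z,U,T)$ be smooth functions supported in $|Z|,|U|\le C$, $|t|\le t_0$, which converge to $b$ in $C^\infty_{\rm loc}$. Suppose that for some $l$ all their derivatives in $(Z,U)$, including those of order zero, are $O((1+|T|)^l)$ uniformly in $\tau$. If $g_\tau\in C_c^\infty$ converge to $g$ in $\Sch'$, then
$$
\int b_\tau e^{-\Psi}g_\tau(W)\,dZ\,dU\,dT\to
\int\Bigl(\int b\,e^{-T\zeta(U)-T^2\zeta(q_0)}g(Z+Tv_0)\,dZ\,dU\Bigr)dT .
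$$
\end{lem*}
\begin{proof}
We have $\partial W/\partial Z=I+O(t^2)$, and all derivatives of $W$ in $(Z,U)$ of positive order are uniformly bounded. So we may use $W$ as a variable instead of $Z$, and the amplitude keeps its bounds. The left hand side becomes $\int g_\tau(W)\Theta_\tau(W)\,dW$, where $\Theta_\tau=\int K_\tau(W,T)\,dT$ and $K_\tau$ is the integral over $U$. Note that $K_\tau$ is supported in a region $|W|\le C'(1+|T|)$.

Now $\operatorname{Re}\zeta_\tau=\ep^2\tau\,dx$ with $0<\ep^2\tau\le1$, and $dx(q)$ has a positive lower bound. Hence $\operatorname{Re}\Psi$ is bounded below, uniformly in $\tau$.

Each derivative of $q$ in $(W,U)$ of positive order is $O(\ep)$. So all such derivatives of $\Psi/T$ are bounded, and $\ell=\nabla_U(\Psi/T)=\zeta_\tau+O(t_0)$ satisfies $|\ell|\ge1/2$. For $|T|\ge1$ we integrate by parts repeatedly, using
$$
e^{-\Psi}=-T^{-1}|\ell|^{-2}\,\bar\ell\cdot\nabla_Ue^{-\Psi}.
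$$
This shows that $K_\tau$ and all its derivatives in $W$ decay faster than any power of $|T|$, uniformly in $\tau$. For bounded $T$ they converge uniformly. Together with the support property, this gives convergence of $\Theta_\tau$ in $\Sch$ to the expected limit, and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{3.1}(1)}\label{3.5}
We may assume that $e$ is real. Differentiate \eqref{ray} with respect to $z$ in the direction $e$, and use
$$
\partial_e\bigl(w(\dot\gamma)\bigr)=F(\partial_e\gamma,\dot\gamma)+\partial_t\bigl(w(\partial_e\gamma)\bigr).
$$
After integrating by parts and inserting a cutoff in $t$, we get
$$
\int E(z,v,t)\,h(\gamma(z,v,t))\,dt=0 .
$$
Here $E$ is a smooth matrix valued function supported in $|t|\leq t_0$, and
\begin{equation}\label{E}
E(z,v,0)(f',0)=A(z,v,0)f'(e,v)\quad\text{for every two--form }f'.
\end{equation}
Since $\gamma=z_\tau+\ep W$, the identity can be written as
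\begin{equation}\label{scaled}
\int E\;e^{-T\zeta_\tau(v)/\ep}\,e^{-T^2\zeta_\tau(q)}\,h_\tau(Z+Tv+\ep T^2q)\,dT=0 .
\end{equation}

Fix $v'\in H$ and put $E_m=\partial_{v'}^mE(0,v_0,0)$. We show by induction on $m\geq0$ that $E_mh_\infty=0$. Pairing this with $\psi_0$ and using \eqref{E} then gives the theorem.

Choose complex vectors $v'_\tau\to v'$ with $\zeta_\tau(v'_\tau)=0$, and apply $\partial^m_{v'_\tau}$ to \eqref{scaled}. This derivative annihilates the first exponential, which is the only factor that could produce negative powers of $\ep$. Next substitute $v=v_\tau+\ep U$, which turns the two exponentials into $e^{-\Psi}$, and integrate against $\psi(Z)\chi(U)$ with $\psi,\chi\in C_c^\infty$.

By the Leibniz rule we get a finite sum of integrals to which Lemma \ref{3.4} applies. Each integrand is a scalar multiple of $(\partial_{v'_\tau}^jE)(\partial^\mu h_\tau)(W)$ for some $j\le m$ and a multi--index $\mu$. The terms with $j<m$ tend to zero, since $E_jh_\infty=0$ by induction. The only term with $j=m$ gives
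$$
\int\Bigl(\int\chi(U)e^{-T\zeta(U)}dU\Bigr)S(T)\,dT=0,
$$
where
$$
S(T)=e^{-T^2\zeta(q_0)}\int E_mh_\infty(Z+Tv_0)\psi(Z)\,dZ .
$$
The last integral is a smooth function of $T$ of polynomial growth.

If $\operatorname{Re}\zeta=0$, then $S$ is tempered and, as $\chi$ is arbitrary, its Fourier transform vanishes. Otherwise $\operatorname{Re}\zeta(q_0)>0$, so $S$ has Gaussian decay. Its two--sided Laplace transform is then entire and vanishes on $\zeta(\R^n)$, which contains a real line. In both cases $S=0$. Since $\psi$ was arbitrary, $S(0)=0$ gives $E_mh_\infty=0$. \qed

\section{Local rigidity}\label{4}

\subsection{Exposed points}\label{4.1}
Let $p\in\partial M$, and write $M=\{x\le0\}$ near $p$ with $dx\neq0$. We call $p$ \textit{exposed} if there is a two--dimensional subspace $\Pi\subset T_p\partial M$ such that each nonzero $v\in\Pi$ is the initial velocity of some geodesic $c$ with $(x\circ c)''(0)>0$. Only one of the many geodesics in each of these directions has to bend outwards. We shall see in \ref{4.5} that this is often automatic.

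\begin{thm*}
Let $p\in\partial M$ be exposed, and let $\Phi_0$ be a boundary identification with $\tilde M$ defined near $p$. Suppose that the data match, in any of the settings \textup{(A)}, \textup{(B)}, \textup{(C)}, for the crossings contained in some neighborhood of $p$. Then $\Phi_0$ extends to an isomorphism of Cartan geometries from a neighborhood of $p$ in $M$ onto an open subset of $\tilde M$.
\end{thm*}

The proof is given in \ref{4.2}--\ref{4.4}.

\subsection{An integral identity}\label{4.2}
Choose coordinates $y$ on $\partial M$ centered at $p$, a local section $\sigma_0(y)$ of $\G|_{\partial M}$, and $X_0\in\g$ such that $\om^{-1}(X_0)$ points outwards at $\sigma_0(0)$. Then $\sigma(x,y)=\Fl_x^{\om^{-1}(X_0)}(\sigma_0(y))$ defines both coordinates $z=(x,y)$, in which $M=\{x\le0\}$, and a local section of $\G$. Do the same for $\tilde M$, starting from $\Phi_0\circ\sigma_0$. This identifies the two bundles near $p$ in a way that extends $\Phi_0$. The $\g$--valued one--form
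$$
w=\sigma^*(\tilde\om-\om)
$$
satisfies $w(\partial_x)=0$ and vanishes along $x=0$. We have to show that $w=0$ on $\{x\le0\}$ near the origin.

Let $\eta_z:\R^n\to V$ be the isomorphism induced by $\sigma^*\om$ at $z$. For $b\in P_+$ put
$$
X=X_b(\eta_zv),\qquad u(t)=\Fl_t^{\om^{-1}(X)}(\sigma(z)),\qquad\gamma(z,v,t)=\pi(u(t)),
$$
so that $\dot\gamma(0)=v$. Let $\mathcal U$ be the set of pairs $(v_0,b)$, with $v_0\in\Pi$ a unit vector, such that the geodesic $\gamma(0,v_0,t)$ has $(x\circ\gamma)''(0)>0$. It is open and projects onto the unit circle of $\Pi$.

Let $(z,v,b)$ be close to $(0,v_0,b_0)$, where $(v_0,b_0)\in\mathcal U$. Then $x\circ\gamma$ is strictly convex on a fixed small interval. It is either non-negative there, or negative exactly on an interval $(t_-,t_+)$ close to $0$, over which $\gamma$ is a crossing. Following \cite{SU}, consider the $\tilde\om$--geodesics
$$
c_t(s)=\pi\bigl(\Fl^{\tilde\om^{-1}(X)}_{s-t}(u(t))\bigr).
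$$
The germ of $c_{t_\pm}$ at $t_\pm$ corresponds to that of $\gamma$. So matching data give:

\smallskip
$(*)$\quad $c_{t_-}$ and $c_{t_+}$ have a common germ at parameters close to $0$, up to reparametrization in cases (B) and (C).

\smallskip\noindent
In cases (B) and (C) this uses that $c_{t_-}$ returns to the boundary at a time close to $0$. Indeed, $\om^{-1}(X)$ and $\tilde\om^{-1}(X)$ agree along $x=0$, so the two geodesics tangent to the boundary at $p$ have the same value of $(x\circ c)''(0)$.

By $(*)$ and \ref{1.2}(b), we have $J_z(c_{t_-})=J_z(c_{t_+})$. The derivative of $c_t$ with respect to $t$ is obtained by transporting the vector $(\om^{-1}(X)-\tilde\om^{-1}(X))(u(t))$ with the flow of $\tilde\om^{-1}(X)$. The value of $\tilde\om$ on this vector is $(\tilde\om-\om)(\dot u(t))$. Writing $u(t)=\sigma(\gamma(t))g(t)$, this equals $\Ad_{g(t)^{-1}}w(\dot\gamma(t))$. Integrating $\frac d{dt}J_z(c_t)$, we get
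\begin{equation}\label{pseudo}
\int_{t_-}^{t_+}A(z,v,t)\,w(\dot\gamma(t))\,dt=0 .
\end{equation}
Here $A$ is smooth in a full neighborhood of $(0,v_0,0)$, and $A(z,v,0)$ is the map $\mathcal A(\sigma(z),X)$ of \ref{2.1} for the connection $\tilde\om$. Thus Lemma \ref{2.1} gives
\begin{equation}\label{factor}
L_{X_b(\eta_zv)}=R(z,v)\,A(z,v,0)\quad\text{with }R\text{ smooth}.
\end{equation}

In case (C) we need one more equation. In the gauge $\sigma$, the curvature forms differ by $dw+[\sigma^*\om,w]+\frac12[w,w]$, and the coframes differ by the class of $w$ modulo $\p$. So $\tr\tilde\kappa=\tr\kappa=0$ gives
\begin{equation}\label{cotton}
\tr\bigl((\eta_z)_*dw\bigr)=B(z)\,w\quad\text{on }\{x\le0\},\quad\text{with }B\text{ smooth}.
\end{equation}

\subsection{Jets at the boundary}\label{4.3}
We first consider very short crossings.

\begin{lem*}
Near the origin, $w$ vanishes to infinite order along $x=0$.
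\end{lem*}
\begin{proof}
Fix $(v_0,b_0)\in\mathcal U$ and a neighborhood of $(0,v_0,b_0)$ on which \eqref{pseudo} holds. Suppose inductively that $w=x^mw_m$ with $m\geq1$ and $w_m$ smooth. Take $dx(v)=0$ and $z=(x,y)$ with $x\uparrow0$. Then $t_-<0<t_+$, and both tend to $0$. Dividing \eqref{pseudo} by $\int_{t_-}^{t_+}x(\gamma(t))^mdt$, we get $A(z,v,0)w_m(v)=0$ at $z=(0,y)$.

By \eqref{factor}, $L_{X_b(\eta_zv)}w_m(v)=0$ for $b$ near $b_0$ and $v\in\ker dx$ near $v_0$. This is polynomial in $v$, so it holds on the complexification of $\ker dx$. Hence Proposition \ref{2.3} applies to $(\eta_z)_*(dx\wedge w_m)$. In case (C), the required trace condition is the coefficient of $x^{m-1}$ in \eqref{cotton}. Thus $dx\wedge w_m=0$ at $z$. Since $w_m(\partial_x)=0$, we conclude that $w_m$ vanishes along $x=0$.
\end{proof}

\subsection{Proof of Theorem \ref{4.1}}\label{4.4}
Let $w_0$ be equal to $w$ for $x\le0$ and to zero for $x>0$. It is smooth by Lemma \ref{4.3}. Suppose that $0\in\supp w_0$.

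By compactness of the circle there is $\delta>0$ such that, for each unit vector $v_0\in\Pi$, the open set
$$
\mathcal B(v_0)=\{b:(v_0,b)\in\mathcal U,\ (x\circ\gamma)''(0)>2\delta\}
$$
is not empty. Replace the coordinate $x$ by $x-\delta|y|^2$. This changes neither $\partial_x$ nor the coordinates of vectors at the origin. Now $w_0$ satisfies \eqref{supp}, and by \eqref{pseudo} every $b\in\mathcal B(v_0)$ gives an annihilating family at $v_0$.

Let $H$, $v_0$ and $f\neq0$ be given by Theorem \ref{3.1}, and let $b\in\mathcal B(v_0)$. By part (1), equation \eqref{factor} and the Leibniz rule, the function
$$
v\mapsto L_{X_b(\eta_0v)}f(e,v)
$$
vanishes at $v_0$ together with all its derivatives in directions from $H$. It is a polynomial, so it vanishes on $H$. In case (C), part (2) and \eqref{cotton} give $\tr((\eta_0)_*f)=0$. Proposition \ref{2.3} now shows that $f=0$, a contradiction. \qed

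\begin{remark*}
The set $\mathcal U$ may be replaced by any open subset that still projects onto the unit circle of $\Pi$. The data entered only through $(*)$, and only for geodesics sufficiently close to one of those given by $\mathcal U$.
\end{remark*}

\subsection{Examples}\label{4.5}
Let $X\in\g_{-1}$ and $Z\in\g_1$. The Campbell--Hausdorff formula shows that $\exp(Z)\exp(tX)P$ has the same $2$--jet as $\exp(tX+\frac12t^2[X,[X,Z]])P$, cf.\ \cite[2.8]{CSZ}. By development, the geodesics $c^{u\exp Z,X}$ have a common velocity, and their accelerations fill an affine space over $\ad_X^2(\g_1)$. Suppose that $\ad_X^2(\g_1)=\g_{-1}$, that the velocity is tangent to $\partial M$, and that the subspace $T_p^{-1}M$ given by $\g_{-1}$ is not. Then some of these geodesics bend outwards.

(1) For conformal structures, $\ad_X^2(\g_1)=\g_{-1}$ for every non-null $X$. If the metrics have a definite subspace of dimension three, then every hyperplane contains a definite plane. So \textit{every boundary point is exposed} for Riemannian signature with $n\ge3$, for Lorentzian signature with $n\geq4$, and for all signatures with $n\ge5$. In these cases the unparametrized geodesics determine the conformal structure near any boundary point, with no convexity assumption.

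(2) For strictly pseudoconvex CR structures, $\g$ has real rank one. So every nonzero $X\in\g_{-1}$ belongs to an $\mathfrak{sl}(2)$--triple containing twice the grading element, and $\ad_X^2(\g_1)=\g_{-1}$. In dimension at least five, every point at which $\partial M$ is not tangent to the contact distribution is therefore exposed.

(3) Some restriction on the type is necessary in setting (A). Take the flat projective geometry on a ball in $\R^m$, $m\ge2$, and a two--form $\beta\ne0$ with compact support in the interior. Add to $\om$ the form $v\mapsto i_v\beta$ with values in $\g_1=V^*$. The $\g_0$--component of the new curvature is nonzero where $\beta$ is. But an element of $\g_1$ that annihilates $\overline X$ lies in $\mathfrak k_X$, which is an $\ad_X$--invariant subalgebra of $\p$. So the developments of the old geodesics are unchanged, and hence so are the lens data.

\section{Global rigidity}\label{5}

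\subsection{Extension of morphisms}\label{5.1}
To apply the local result repeatedly, we need to extend a morphism to the boundary of its domain.

\begin{lem*}
Let $D$ be an open coordinate half--ball or punctured ball with center $p$, and let $\Phi$ be a morphism over $D$ with base map $\ph$. Let $c$ be a geodesic with $c(0)=p$ and $c(t)\in D$ for small $t<0$. Suppose that $\ph(c(t))$ moves monotonically along a compact immersed arc as $t\uparrow0$. Then $\Phi$ extends smoothly, as a morphism, over the closure of $D$ near $p$.
\end{lem*}
\begin{proof}
Let $u(t)$ be the flow line of $\om^{-1}(X)$ over $c$. Choose a smooth lift $\nu(s)$ of the arc to $\tilde\G$, and a curve $g(s)$ in $G$ with left logarithmic derivative $\tilde\om(\dot\nu)$. Write $\Phi(u(t))=\nu(s(t))b(t)$ with $b(t)\in P$. Then $g(s(t))b(t)$ has logarithmic derivative $X$, so it is a left translate of $\exp(tX)$. As $s(t)$ converges for $t\uparrow0$, so do $b(t)$ and $\Phi(u(t))$.

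The map $\Phi$ is a local isometry for the Riemannian metrics that $\om$ and $\tilde\om$ induce from an inner product on $\g$. Let $\sigma$ be a local section through $u(0)$. After shrinking $D$, the set $\sigma(D)$ has small intrinsic diameter, so $\Phi\circ\sigma$ has values in a compact coordinate neighborhood of $\lim\Phi(u(t))$. The equation $(\Phi\circ\sigma)^*\tilde\om=\sigma^*\om$ expresses the derivative of $\Phi\circ\sigma$ as a smooth function of the point and the value. Hence all derivatives are bounded, and the claim follows.
\end{proof}

\subsection{Layer stripping}\label{5.2}
Let $r:M\to(-\infty,0]$ be smooth with $r^{-1}(0)=\partial M$. We call $p\in M$ \textit{accessible} if $dr(p)\ne0$ and $\ker dr(p)$ contains a two--dimensional subspace, each nonzero vector of which is the initial velocity of a geodesic $c$ such that

(i) $(r\circ c)''(0)>0$, and

(ii) if $p$ is an interior point, then $c$ extends to a crossing with $r(c(t))>r(p)$ for all $t\ne0$.

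This replaces the convex foliation condition of \cite{SUV}. It is imposed on only one of the two geometries.

\begin{thm*}
Let $M$ and $\tilde M$ be compact and connected, with nonempty boundaries. Suppose that the data match, in any of the settings \textup{(A)}, \textup{(B)}, \textup{(C)}, for a boundary identification $\Phi_0$. Let $r_0<0$, and suppose that all points of $\{r>r_0\}$ are accessible.

\textup{(1)} $\Phi_0$ extends to a morphism from $\{r>r_0\}$ to $\tilde M$.

\textup{(2)} If $\{r\le r_0\}$ is a single point and lies on a crossing, then $\Phi_0$ extends to an isomorphism of the two geometries.
\end{thm*}
\begin{proof}
(1) Put $U_s=\{r>s\}$. Call $s\in[r_0,0)$ \textit{good} if $\Phi_0$ extends to a morphism $\Phi$ over $U_s$ whose base map $\ph$ sends interior points to interior points. The gradient flow of $r$ connects each point of $U_s$ to $\partial M$, so $\Phi$ is unique. For the same reason, local extensions of $\Phi_0$ or $\Phi$ to thin flow boxes along a level set agree on overlaps. By Theorem \ref{4.1}, all $s$ close to $0$ are good. The infimum $s$ of the good numbers is good. Suppose that $s>r_0$. It suffices to extend $\Phi$ to a neighborhood of each point $p$ of $\Sigma=\{r=s\}$, with $\ph(p)$ in the interior.

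Let $c$ be any crossing through $p$ as in (i) and (ii), and let $\tilde c$ be the matching crossing of $\tilde M$. By \ref{1.2}(b), $\ph\circ c$ follows $\tilde c$ for $t<0$. It cannot reach the end of $\tilde c$, since it stays in the interior. So by Lemma \ref{5.1}, $\Phi$ extends smoothly up to $\Sigma$ near $p$. Now $\ph\circ c$ is a geodesic through $t=0$ which stays in $\tilde M$ on both sides, while $\tilde c$ leaves $\tilde M$ transversally at its end. Hence $\ph(p)$ is an interior point, and $\ph\circ c$ parametrizes $\tilde c$.

Near $p$, the map $\Phi$ restricts to a boundary identification between $\{r\le s\}$ and the side of $\ph(\Sigma)$ opposite to the image of $U_s$. We apply Remark \ref{4.4}, with $\mathcal U$ given by the open conditions (i) and (ii). Let $\gamma$ be a geodesic close to $c$ which passes through $\{r\le s\}$ during $[t_-,t_+]$. It extends to a crossing of $M$ that lies in $U_s$ at all other times. By continuous dependence on initial data, the matching crossing is parametrized by a geodesic $\tilde\gamma$ close to $\ph\circ c$, which equals $\ph\circ\gamma$ for $t\le t_-$. In the notation of \ref{4.2}, $\tilde\gamma=c_{t_-}$.

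Followed backwards from its end, $\tilde\gamma$ runs through the arc $\ph\circ\gamma|_{t\ge t_+}$, which is a part of $c_{t_+}$. In case (A) the parameters agree. In the other cases they are close, as one sees by comparing arc lengths, because both curves are $C^1$--close to $\ph\circ c$. This proves $(*)$.

So $\Phi$ extends to the other side of $\Sigma$ near $p$. The extension is smooth across $\Sigma$, since it intertwines the flows of a transversal constant vector field. This contradicts the choice of $s$, so $r_0$ is good.

(2) Apply Lemma \ref{5.1} to a crossing through the remaining point $p$, up to its first visit there. As above, $\Phi$ extends over $p$. The map $\ph$ is a local diffeomorphism at $p$ with values in $\tilde M$, so $\ph(p)$ is an interior point. Thus $\ph$ is a local diffeomorphism of compact connected manifolds with boundary, and hence a covering. Each point of $\partial\tilde M$ has exactly one preimage, so $\ph$ is a diffeomorphism.
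\end{proof}

\subsection{Rigid domains}\label{5.3}
Call $M$ \textit{lens rigid} if every compact connected geometry with its lens data is isomorphic to it by an extension of the boundary identification.

Take any geometry, with coordinates $z$ and a section $\sigma$ near a point $z=0$. On a fixed time interval, the geodesics $c=c^{\sigma(z),X}$ with $X\in\n$ and $|X|=1$ have speed bounded below and acceleration bounded above. So $(|c|^2)''$ has a positive lower bound inside small balls $|z|\le R$. For small $R$ it follows that these geodesics extend to crossings of the ball, and that every point $z\ne0$ is accessible for $r=|z|^2-R^2$. In the homogeneous model, the dilations generated by the grading element carry such a ball to balls that exhaust the big cell $\exp(\n)P$. Theorem \ref{5.2} therefore gives:

\begin{cor*}
In a geometry of non-projective type, every sufficiently small coordinate ball is lens rigid. Every compact subset of the big cell of $G/P$ is contained in a lens rigid ball. In the settings \textup{(B)} and \textup{(C)}, these balls are already determined by their scattering data.
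\end{cor*}

For example, let $n\geq3$, and replace the interior of a round ball in Euclidean $\R^n$ by an arbitrary compact connected Riemannian manifold, glued in smoothly. Suppose that every circle or line which enters it transversally, continued as a conformal circle, first comes out where it would have left the ball, and along the same circle or line. Then the new interior is conformally diffeomorphic to the ball.

Our arguments use the full class of geodesics. They do not decide whether a smaller class suffices, such as the chains of a CR structure, nor how far the accessibility assumption can be weakened.

\end{document}
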